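\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\im}{Im}

\title[Spectral multiplicity and genus]{The spectral multiplicity of a minimal interval exchange is at most its genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Two of the oldest theorems about interval exchange transformations (IETs) are finiteness statements. Oseledets \cite{Os} showed in 1966 that a minimal exchange of $d$ intervals has spectral multiplicity at most $d$, and at most $d-1$ if it is ergodic. The multiplicity of the eigenvalue $1$ counts ergodic components, and for this one eigenvalue Katok \cite{Ka} and Veech \cite{V78} cut the bound in half: there are at most $g$ ergodic measures, where $g\le d/2$ is the genus. Examples of Sataev \cite{Sa}, Keane \cite{Ke} and Fickenscher \cite{Fi} show that $g$ is optimal. Later work considered objects more general than ergodic measures. Chaika and Masur \cite{CM} found a generic measure that is not ergodic, and Cyr and Kra \cite{CK} and Masur \cite{Ma} bounded the number of generic measures. For the rest of the spectrum we know of no improvement on the general bound of Oseledets; see \cite{Da,KL} for surveys of multiplicity. Almost every IET has simple spectrum \cite{V84}, while Oseledets \cite{Os}, Robinson \cite{Ro} and Ageev \cite{Ag} constructed ergodic ones that do not.

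This paper shows that the Katok--Veech bound holds on the whole spectrum.

Let $U$ be a unitary operator, or a strongly continuous unitary flow, on a separable Hilbert space. For a transformation or flow preserving a measure $\mu$ we take its action on $L^2(\mu)$.

\begin{defin}
The \emph{spectral multiplicity} of $U$ is the least number of vectors whose orbits span a dense subspace. The spectrum is \emph{simple} if this number is $1$. The \emph{continuous multiplicity} is the spectral multiplicity of $U$ on the orthogonal complement of its eigenvectors.
\end{defin}

\begin{defin}
An IET is \emph{minimal} if every forward orbit is dense. A straight line flow on a closed translation surface is \emph{minimal} if every infinite half-trajectory is dense.
\end{defin}

The proof of the Katok--Veech bound pairs two invariant measures and finds that their intersection number is zero. A point of the continuous spectrum carries neither a measure nor an eigenfunction, so that argument does not apply to it. We show that its conclusion holds nevertheless.

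\begin{thm}\label{thm:iet}
Let $T$ be a minimal exchange of $d$ intervals whose permutation has genus $g$, and let $\mu$ be any $T$-invariant probability measure. Then the spectral multiplicity of $(T,\mu)$ is at most $g$. The continuous multiplicity is moreover at most $(d-1)/2$.
\end{thm}

\begin{thm}\label{thm:flow}
A minimal straight line flow on a translation surface of genus $g$, with any invariant probability measure, has spectral multiplicity at most $g$ and continuous multiplicity at most $g-1$.
\end{thm}

No Diophantine or recurrence condition is assumed. In low complexity this determines the multiplicity, and it also constrains how the ergodic measures of a non-uniquely ergodic system are related.

\begin{cor}\label{cor}
\begin{enumerate}
\item Every IET on at most four intervals that is ergodic for Lebesgue measure has simple spectrum. So does every straight line flow in genus two that is ergodic for area.
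\item Suppose a minimal $4$-IET, or a minimal flow in genus two, has two ergodic measures. Then the continuous parts of their maximal spectral types are mutually singular. In particular the two systems can be isomorphic only if they have discrete spectrum.
\end{enumerate}
\end{cor}

The bounds are attained in every genus, even by the continuous spectrum.

\begin{thm}\label{thm:sharp}
For every $m\ge1$ there is a minimal IET of genus $m$ on $2m+1$ intervals, and a minimal flow in genus $m+1$, whose continuous multiplicity for Lebesgue measure is $m$.
\end{thm}

For $m\geq 2$ these examples are not ergodic. The ergodic examples of \cite{Os,Ro} are finite group extensions. They obtain multiplicity $m$ from an irreducible representation of dimension $m$, and so use at least $m^2$ sheets. A different mechanism shows that linear growth is the right order for ergodic systems too.

\begin{thm}\label{thm:erg}
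For every even $m\ge2$ there is a minimal, uniquely ergodic IET on at most $18m$ intervals, and a minimal, uniquely ergodic flow in genus $6m+1$, with spectral multiplicity at least $m$.
\end{thm}

\textbf{Remark:}
The largest multiplicity of an ergodic $d$-IET, $d\geq 3$, therefore lies between $d/18-2$ and $(d-1)/2$. We do not determine the best constant in the ergodic case, and we do not know if an ergodic $5$-IET can have multiplicity two. For flows the threshold is exactly genus three. Indeed a regular $S_3$-cover of the square torus branched over one point has genus three, its irrational directions are ergodic \cite{V89}, and the two dimensional representation of the deck group forces multiplicity two.

\section{Twisted periods}

We use the usual notation for an IET $T$ of $I=[0,|I|)$. An alphabet $\calA$ of $d$ letters labels the exchanged intervals $I_\alpha$, which are closed on the left and open on the right. Bijections $\pi_t,\pi_b:\calA\to\{1,\dots,d\}$ give the order of the $I_\alpha$ and of the $TI_\alpha$. Write $\beta<_t\alpha$ if $\pi_t(\beta)<\pi_t(\alpha)$, and define $<_b$ in the same way. The matrix $\Omega$ given by
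$$(\Omega c)_\alpha=\sum_{\beta<_b\alpha}c_\beta-\sum_{\beta<_t\alpha}c_\beta$$
is antisymmetric, and the \emph{genus} of the permutation is half its rank.

The domain of any IET splits into finitely many invariant sets, each a finite union of intervals, on each of which the map is periodic or minimal (see \cite[Section 14.5]{KH}). Hence ergodicity for Lebesgue measure implies minimality, and the same is true for straight line flows. Invariant probability measures of a minimal IET have no atoms.

Let $u\in\C^{\calA}$ have all entries of modulus one, and let $\one=(1,\dots,1)$. Define
$$(\Omega_uc)_\alpha=\sum_{\beta<_b\alpha}u_\beta c_\beta-u_\alpha\sum_{\beta<_t\alpha}c_\beta,$$
$$Z_u=\Big\{c\in\C^{\calA}:\sum_\alpha c_\alpha=\sum_\alpha u_\alpha c_\alpha\Big\},\qquad
N_u=\{c\in Z_u:\Omega_uc\in\C(\one-u)\},$$
and put
$$r(u)=\dim Z_u-\dim N_u.$$
If $u\ne\one$ then $\dim Z_u=d-1$.

For the rest of this section $T$ is minimal, $\mu$ is an invariant probability measure, and $h\in\R^{\calA}$ has positive entries. We view $h$ as a roof function, equal to $h_\alpha$ on $I_\alpha$. For $\theta\in\R$ let $u_\alpha(\theta)=e^{i\theta h_\alpha}$. Let $\sigma$ be a nonzero finite Borel measure on $\R$.

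\begin{defin}
An \emph{intertwiner} is a bounded linear map $j:L^2(\mu)\to L^2(\sigma)$ such that
$$j(f\circ T^{-1})=u_\alpha\cdot jf\quad\text{whenever $f$ is supported in $I_\alpha$.}$$
Its \emph{period vector} is the $\C^{\calA}$-valued function $c=(j\chi_{I_\alpha})_{\alpha\in\calA}$ of $\theta$. Intertwiners $j_1,\dots,j_m$ are \emph{independent} if $\sum\varphi_kj_k=0$ with $\varphi_k\in L^\infty(\sigma)$ only when all $\varphi_k=0$.
\end{defin}

Every combination $\sum\varphi_kj_k$ of this kind is again an intertwiner. Both upper bounds come from the following statement.

\begin{thm}\label{thm:main}
If $\sigma$ has no atoms and there are $m$ independent intertwiners, then $2m\le r(u(\theta))$ for $\sigma$-almost every $\theta$.
\end{thm}

\subsection{Outline of proof}

For fixed $\theta$, think of $x\mapsto (j\chi_{[0,x)})(\theta)$ as a plane curve. The map $T$ cuts this curve into $d$ arcs, rotates them, and reassembles the same curve. If the curve enclosed a well defined signed area, the two polygons formed by the chords of the arcs would have equal area. The curve is too rough for this, but polygons inscribed along a long orbit of $T$ are an adequate substitute. This is Proposition~\ref{prop:area}, and it says that period vectors are isotropic for a Hermitian form on $Z_u$. A period vector is in the radical of the form when the $d$ rotations have a common center. Proposition~\ref{prop:center} shows that this produces an eigenfunction, so it cannot happen in the continuous spectrum. In Section~\ref{sec:bounds} we bound the rank of the form. The last two sections contain the examples.

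Area forms of this kind go back to Veech's work on flat surfaces \cite{V93}. Twisted cohomology and twisted cocycles were used by Forni \cite{Fo} and by Bufetov and Solomyak \cite{BS} to study the regularity of spectral measures.

\subsection{Isotropy of period vectors}

For a list of complex numbers put
$$a(w_1,\dots,w_n)=\im\sum_{k<l}\overline{w_k}w_l.$$
This is twice the signed area of the polygon with successive sides $w_1,\dots,w_n$, closed by a chord. For $c\in Z_u$ let
$$Q_u(c)=a\big((c_\alpha)\text{ in the order }<_t\big)-a\big((u_\alpha c_\alpha)\text{ in the order }<_b\big).$$

\begin{lem}\label{lem:form}
If $Q_u$ vanishes on a subspace $W\subset Z_u$ and $W\cap N_u=0$, then $2\dim W\le r(u)$.
\end{lem}

\begin{proof}
Consider the sesquilinear form $\omega(c,c')=\sum_\alpha(\Omega_uc)_\alpha\overline{u_\alpha c'_\alpha}$ on $Z_u$. With $v_\alpha=u_\alpha c_\alpha$,
$$\omega(c,c)=\sum_{\beta<_b\alpha}v_\beta\overline{v_\alpha}-\sum_{\beta<_t\alpha}c_\beta\overline{c_\alpha}.$$
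For any list $w$ we have
$$\sum_{k<l}w_k\overline{w_l}=\tfrac12\Big(\big|\sum w_k\big|^2-\sum|w_k|^2\Big)-i\,a(w).$$
The real parts for $v$ and $c$ agree because $c\in Z_u$. So $\omega(c,c)=iQ_u(c)$, and $-i\omega$ is Hermitian with quadratic form $Q_u$.

A vector $b$ satisfies $\sum b_\alpha\overline{u_\alpha c'_\alpha}=0$ for all $c'\in Z_u$ exactly when $(\overline{b_\alpha}u_\alpha)_\alpha$ is a multiple of $u-\one$, that is, when $b\in\C(\one-u)$. Hence the radical of $\omega$ is $N_u$. By polarization $W$ embeds as a totally isotropic subspace of the nondegenerate Hermitian space $Z_u/N_u$, and so has at most half its dimension.
\end{proof}

\begin{prop}\label{prop:area}
The period vector $c$ of an intertwiner $j$ satisfies $c(\theta)\in Z_{u(\theta)}$ and $Q_{u(\theta)}(c(\theta))=0$ for $\sigma$-almost every $\theta$.
\end{prop}

\begin{proof}
For an interval $K\subset I_\alpha$ the definition gives
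\begin{equation}\label{eq:rotate}
j\chi_{TK}=u_\alpha\, j\chi_K.
\end{equation}
Thus $\sum c_\alpha=j\chi_I=\sum u_\alpha c_\alpha$, which is the first claim.

If $\calP$ is a partition of an interval into subintervals $K_1,\dots,K_n$, listed from left to right, set
$$a(\calP)=a(j\chi_{K_1},\dots,j\chi_{K_n})\in L^1(\sigma).$$
When $\calP$ refines $\calQ$, linearity of $j$ gives
\begin{equation}\label{eq:refine}
a(\calP)=a(\calQ)+\sum_{K\in\calQ}a(\calP|_K).
\end{equation}
In particular, cutting one interval $K$ into two pieces $K',K''$ changes $a$ by the function $\im(\overline{j\chi_{K'}}\,j\chi_{K''})$. By Cauchy--Schwarz its $L^1(\sigma)$ norm is at most $\|j\|^2\mu(K)$.

Now let $\calP$ be any partition of $I$ into intervals that refines $\{I_\alpha\}$. Then $T\calP$ refines $\{TI_\alpha\}$. Since $|u_\alpha|=1$, equation (\ref{eq:rotate}) shows that $a(T\calP|_{TI_\alpha})=a(\calP|_{I_\alpha})$. By (\ref{eq:refine}),
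\begin{equation}\label{eq:difference}
Q_u(c)=a(\calP)-a(T\calP).
\end{equation}

Let $\calQ_n$ be the partition of $I$ cut out by the points $T^k0$, $1\le k\le n$, and let $\calP_n$ be its common refinement with $\{I_\alpha\}$. The left endpoints of $T\calP_n$ are the points $T^k0$, $1\le k\le n+1$, together with the left endpoints of the $TI_\alpha$. So each of $\calP_n$ and $T\calP_n$ is obtained from $\calQ_n$ by at most $d$ cuts. By (\ref{eq:difference}),
$$\|Q_u(c)\|_{L^1(\sigma)}\le 2d\,\|j\|^2\max_{K\in\calQ_n}\mu(K).$$
The right side tends to $0$, because the orbit of $0$ is dense and $\mu$ has no atoms.
\end{proof}

\begin{prop}\label{prop:center}
Suppose $\sigma$ has no atoms. Let $j$ be an intertwiner whose period vector satisfies $\Omega_uc=p\,(\one-u)$ almost everywhere, for some $p\in L^\infty(\sigma)$. Then $j=0$.
\end{prop}

\begin{proof}
For $x\in I_\alpha$, equation (\ref{eq:rotate}) gives
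\begin{equation}\label{eq:affine}
j\chi_{[0,Tx)}=\sum_{\beta<_b\alpha}u_\beta c_\beta+u_\alpha\Big(j\chi_{[0,x)}-\sum_{\beta<_t\alpha}c_\beta\Big)=u_\alpha\, j\chi_{[0,x)}+(\Omega_uc)_\alpha.
\end{equation}
Hence $F(x)=j\chi_{[0,x)}-p$ satisfies $F(Tx)=u_\alpha F(x)$ on $I_\alpha$. The map $F:I\to L^2(\sigma)$ is bounded and continuous, so it defines an element of $L^2(\mu\times\sigma)$. By Fubini's theorem, for $\sigma$-almost every $\theta$ the section $F_\theta\in L^2(\mu)$ satisfies $F_\theta\circ T=e^{i\theta h}F_\theta$.

If such an $F_\theta$ is nonzero, then $e^{i\theta y}F_\theta(x)$ is an eigenfunction of frequency $\theta$ for the special flow over $(T,\mu)$ with roof $h$. Eigenfunctions of distinct frequencies are orthogonal, so this happens for only countably many $\theta$. As $\sigma$ has no atoms, $F(x)=0$ for all $x$ in a set of full $\mu$ measure. For $x<x'$ in that set $j\chi_{[x,x')}=0$, and these indicator functions span a dense subspace of $L^2(\mu)$.
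\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $j_1,\dots,j_m$ be independent, with period vectors $c^1,\dots,c^m$. Outside a countable set of $\theta$ we have $u\ne\one$. We claim that the vectors
$$\Omega_uc^1,\ \dots,\ \Omega_uc^m,\ \one-u$$
are linearly independent almost everywhere. If not, then on a set of positive measure we can measurably choose a unit vector $(\varphi_1,\dots,\varphi_m,p)$ with $\sum\varphi_k\Omega_uc^k=p\,(\one-u)$. The $\varphi_k$ are not all zero, since $u\neq\one$. Extend these functions by zero. Proposition~\ref{prop:center} gives $\sum\varphi_kj_k=0$, contrary to independence.

So for almost every $\theta$ the span $W$ of $c^1(\theta),\dots,c^m(\theta)$ has dimension $m$ and meets $N_{u(\theta)}$ only in $0$. Apply Proposition~\ref{prop:area} to the countably many combinations of the $j_k$ with constant coefficients in $\mathbb{Q}(i)$. It shows that, for almost every $\theta$, the space $W$ lies in $Z_{u(\theta)}$ and $Q_{u(\theta)}$ vanishes on a dense subset of $W$, hence on $W$. Lemma~\ref{lem:form} finishes the proof.
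\end{proof}

\begin{rem}\label{rem:KV}
The Katok--Veech bound is the case where $\sigma$ is the point mass at $0$. An invariant function $\psi\in L^2(\mu)$ gives an intertwiner $jf=\int f\psi\,d\mu$. If $\Omega c=0$, then by (\ref{eq:affine}) the continuous function $x\mapsto j\chi_{[0,x)}$ is $T$-invariant. It is then constant, so $\psi=0$. By Proposition~\ref{prop:area} and Lemma~\ref{lem:form} the invariant functions have dimension at most $r(\one)/2=g$. Thus $\mu$ has at most $g$ ergodic components.
\end{rem}

\section{Getting the bounds}\label{sec:bounds}

We use the spectral theorem in the following form. The spectral multiplicity is the supremum of the continuous multiplicity and the dimensions of the eigenspaces. If a unitary flow $U_t$ on $H$ has continuous multiplicity at least $m\geq 1$, then there are a nonzero finite measure $\sigma$ on $\R$ without atoms and a bounded surjection
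$$\Psi=(\Psi_1,\dots,\Psi_m):H\to L^2(\sigma)^m,\qquad \Psi U_t=e^{i\theta t}\Psi.$$
The same holds for the powers of one operator, with $t\in\Z$. By surjectivity,
\begin{equation}\label{eq:indep}
\text{if $\varphi_k\in L^\infty(\sigma)$ and }\sum\varphi_k\Psi_k=0,\text{ then all }\varphi_k=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:iet}]
Eigenvalues of an ergodic system are simple. So by Remark~\ref{rem:KV} every eigenspace has dimension at most $g$.

Suppose the continuous multiplicity is at least $m\geq 1$. Take $Uf=f\circ T^{-1}$ and $h=\one$. Then $\Psi_1,\dots,\Psi_m$ are independent intertwiners. Here $u=e^{i\theta}\one$ and $\Omega_u=e^{i\theta}\Omega$, so $N_u$ contains $Z_u\cap\ker\Omega$ and $r(u)\le2g$. Also $r(u)\le d-1$ when $u\ne\one$. Theorem~\ref{thm:main} gives $2m\le\min\{2g,d-1\}$.
\end{proof}

Now let $X$ be a closed translation surface of genus $g$ whose vertical flow $\phi_t$ is minimal. Saddle connections are allowed. Choose a horizontal segment $I$ whose closure is embedded and contains no singularity. Cut $I$ at the points whose forward trajectory hits a singularity or an endpoint of $I$ before returning to the interior of $I$. The first return map, made right continuous, is a minimal exchange $T$ of the resulting $d$ intervals $I_\alpha$, and the return time is a constant $h_\alpha$ on $I_\alpha$. The interior of $I_\alpha$ sweeps out an open rectangle $R_\alpha$ during the times $0<t<h_\alpha$. These rectangles are disjoint and their closures cover $X$. So $\phi_t$ is the special flow over $T$ with roof $h$, and each invariant probability measure is a multiple of $\mu\times\mathrm{Leb}$ for a $T$-invariant $\mu$.

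\begin{lem}\label{lem:rank}
If $u=u(\theta)\ne\one$, then $r(u)\le2g-2$.
\end{lem}

\begin{proof}
Fix $\eta>0$ with $2\eta<\min h_\alpha$, so small that the closure of $I$ sweeps out an embedded rectangle during the times $[-\eta,\eta]$. Let $B$ be its interior. The union of $B$ and the $R_\alpha$ is an open disc with $d$ strips attached, and has Euler characteristic $1-d$. Its complement $\Gamma$ is a finite graph made of vertical segments. These are the two vertical sides of $B$, and the vertical sides of each $R_\alpha$ between heights $\eta$ and $h_\alpha-\eta$. The Euler characteristic of $\Gamma$ is
$$(2-2g)-(1-d)=d+1-2g,$$
so at least this many components of $\Gamma$ are trees.

Let $\Phi$ be the space of continuous functions $\varphi:\Gamma\to\C$ that satisfy $d\varphi/dy=i\theta\varphi$ along every edge, where $y$ is the vertical coordinate. Each tree component carries a nonzero solution. Hence $\dim\Phi\ge d+1-2g$.

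Let $x_0<\dots<x_d$ be the endpoints of the $I_\alpha$, and $x_0'<\dots<x_d'$ those of the $TI_\alpha$. The points $\phi_\eta x_k$ and $\phi_{-\eta}x'_k$ are the endpoints of the segments listed above. For $\varphi\in\Phi$ put
$$v_k=e^{-i\theta\eta}\varphi(\phi_\eta x_k),\qquad v'_k=e^{i\theta\eta}\varphi(\phi_{-\eta}x'_k).$$
These numbers determine $\varphi$. The sides of $B$ give $v_0=v_0'$ and $v_d=v_d'$. The sides of $R_\alpha$ give
$$v'_{\pi_b(\alpha)-1}=u_\alpha v_{\pi_t(\alpha)-1},\qquad v'_{\pi_b(\alpha)}=u_\alpha v_{\pi_t(\alpha)}.$$
Set $c_\alpha=v_{\pi_t(\alpha)}-v_{\pi_t(\alpha)-1}$, so that $u_\alpha c_\alpha=v'_{\pi_b(\alpha)}-v'_{\pi_b(\alpha)-1}$. Telescoping shows that $c\in Z_u$ and that
$$(\Omega_uc)_\alpha=(v'_{\pi_b(\alpha)-1}-v_0)-u_\alpha(v_{\pi_t(\alpha)-1}-v_0)=-v_0(1-u_\alpha).$$
Thus $c\in N_u$. If $c=0$, then $v_0=0$ because $u\ne\one$. In that case all $v_k$ and $v_k'$ vanish, and $\varphi=0$. So $\Phi$ embeds in $N_u$, and
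$$r(u)\le(d-1)-(d+1-2g)=2g-2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
The flow has at most $g$ ergodic measures \cite{Ka}, so its eigenspaces have dimension at most $g$.

Suppose the continuous multiplicity of $U_t\psi=\psi\circ\phi_{-t}$ is at least $m\geq1$. Use the coordinates $(x,y)$ of the special flow, and keep $\eta$ as above. For $f\in L^2(\mu)$ and $0<s\le\eta$ let $f^s(x,y)=f(x)\chi_{[0,s)}(y)$. If $f$ is supported in $I_\alpha$, then $U_{h_\alpha}f^s=(f\circ T^{-1})^s$. Therefore the maps $j_kf=\Psi_kf^\eta$ are intertwiners.

To check independence, suppose that $\Psi'=\sum\varphi_k\Psi_k$ vanishes on every $f^\eta$. Since convolution is commutative and $2\eta<\min h_\alpha$,
$$\int_0^\eta U_tf^s\,dt=\int_0^sU_tf^\eta\,dt.$$
Applying $\Psi'$ gives $\big(\int_0^\eta e^{i\theta t}dt\big)\Psi'f^s=0$. The first factor vanishes only on a countable set, so $\Psi'f^s=0$. The functions $U_tf^s$ span a dense subspace. Hence $\Psi'=0$, and all $\varphi_k=0$ by (\ref{eq:indep}). Theorem~\ref{thm:main} and Lemma~\ref{lem:rank} now give $m\le g-1$.
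\end{proof}

\begin{rem}
The surface entered the bound on the continuous multiplicity only through Lemma~\ref{lem:rank}. For arbitrary positive heights $h_\alpha$ over a minimal $d$-IET, the same proof shows that the special flow has continuous multiplicity at most $(d-1)/2$.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor}]
In all these cases the system is minimal, and the continuous multiplicity is at most $1$ for every invariant measure. Part (1) follows since ergodicity makes the eigenvalues simple. For part (2) use the average of the two ergodic measures. Its $L^2$ space is the direct sum of theirs, so a common continuous spectral component would have multiplicity at least two.
\end{proof}

\section{Getting equality}

Both of our constructions move the discontinuities of a step function along the orbit of a rotation, an idea due to Veech \cite{V69}. Let $\T=\R/\Z$ and $Rx=x+\rho$ with $\rho$ irrational. Call an integer $q>1$ \emph{good} if $q\equiv1\pmod 4$ and there is an integer $p$ prime to $q$ with
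$$0<\epsilon(q):=q\rho-p<q^{-2}.$$
By Baire's theorem we may fix $\rho$ so that there are infinitely many good $q$.

Fix $m\ge1$. Choose good $q_1<q_2<\cdots$ and put
$$\epsilon_n=\epsilon(q_n),\qquad \gamma_n=m(\epsilon_1+\dots+\epsilon_n),\qquad\gamma=\lim\gamma_n,\qquad K_n=m(q_1+\dots+q_{n-1}).$$
Let the $q_n$ grow so fast that
$$\gamma<1,\qquad\sum q_n\epsilon_n<\infty,\qquad K_n=o(q_n),\qquad\gamma-\gamma_n=o(\epsilon_n).$$
Let $S$ be the first return map of $R$ to $[0,\gamma)$. It is an ergodic exchange of at most three intervals. Eigenvalues of such maps are analyzed in general by Guenais and Parreau \cite{GP}. We give a direct proof of the case we need.

\begin{lem}\label{lem:eigen}
The eigenvalues of $S$ are exactly the $m^{th}$ roots of unity, and $\gamma\notin\Z\rho+\Z$.
\end{lem}

\begin{proof}
Extend a function on $[0,\gamma)$ to $\T$ by taking its value at the first entry to $[0,\gamma)$. This shows that $z$ is an eigenvalue of $S$ exactly when there is a measurable $\psi$ of modulus one on $\T$ with
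\begin{equation}\label{eq:eigen}
\psi\circ R=z^{\chi_{[0,\gamma)}}\psi.
\end{equation}

Let $E_n=[\gamma_{n-1},\gamma_{n-1}+\epsilon_n)$, where $\gamma_0=0$. The interval $[\gamma_{n-1},\gamma_n)$ is the disjoint union of the $R^{lq_n}E_n$, $0\le l<m$. Therefore
\begin{equation}\label{eq:cob}
\chi_{[\gamma_{n-1},\gamma_n)}=m\chi_{E_n}+w_n-w_n\circ R,\qquad w_n=\sum_{l=0}^{m-1}\sum_{k=1}^{lq_n}\chi_{R^kE_n}.
\end{equation}
The support of $w_n$ has measure at most $mq_n\epsilon_n$. By Borel--Cantelli, $w=\sum w_n$ is almost everywhere a finite sum. If $z^m=1$, then $\psi=z^{-w}$ solves (\ref{eq:eigen}).

For the converse let $\ell_n=q_n\lfloor 1/(2q_n\epsilon_n)\rfloor$. Then $R^{\ell_n}$ is a rotation by at most $1/(2q_n)$, and $\ell_n\epsilon_n\to1/2$. Let $V_n(x)$ be the number of $0\le k<\ell_n$ with $R^kx\in[0,\gamma)$. We count the visits to three subintervals separately.

The interval $[\gamma_n,\gamma)$ is visited only from a set of measure at most $\ell_n(\gamma-\gamma_n)=o(1)$.

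By (\ref{eq:cob}), outside a set of measure $o(1)$ the number of visits to $[\gamma_{n-1},\gamma_n)$ is $m$ times the number of visits to $E_n$. For $0<k<\ell_n$ the distance from $k\rho$ to $\Z$ is at least $1/(2q_n)$ if $q_n\nmid k$, and is a positive multiple of $\epsilon_n$ otherwise. So the sets $R^{-k}E_n$, $0\le k<\ell_n$, are disjoint. Their total measure tends to $1/2$.

Finally $\gamma_{n-1}\equiv K_n\rho\pmod 1$. Writing $\{\cdot\}$ for the fractional part, we get
$$\chi_{[0,\gamma_{n-1})}=\gamma_{n-1}+v-v\circ R,\qquad v(x)=\sum_{k=1}^{K_n}\{x-k\rho\}.$$
The function $v$ has constant slope and $K_n$ jumps. So the number of visits to $[0,\gamma_{n-1})$ is constant outside a set of measure at most $K_n/(2q_n)=o(1)$.

Thus there are integers $N_n$ such that each of the sets $\{V_n=N_n\}$ and $\{V_n=N_n+m\}$ has measure tending to $1/2$. If (\ref{eq:eigen}) holds, then $z^{V_n}=\psi\circ R^{\ell_n}/\psi\to1$ in measure, which forces $z^m=1$. If $\gamma$ were in $\Z\rho+\Z$, the argument of the previous paragraph would apply to $[0,\gamma)$ with a fixed $v$. Then $V_n$ would be constant outside a set of measure $o(1)$, which it is not.
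\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $T=S^m$. It exchanges at most $2m+1$ intervals and has no periodic points. If it were not minimal, it would have an invariant finite union of intervals $D$ with a boundary point $x\in(0,\gamma)$. By Lemma~\ref{lem:eigen} the $R$-orbit of $x$ meets $\{0,\gamma\}$ at most once. So $T^k$ is a translation near $x$ either for all $k>0$ or for all $k<0$. This gives $D$ infinitely many boundary points, a contradiction.

By Lemma~\ref{lem:eigen}, $S$ cyclically permutes $m$ sets that partition $[0,\gamma)$. These sets are $T$-invariant, and $S$ conjugates the restrictions of $T$ to one another. The eigenfunctions of $T$ lie in the span of those of $S$, which has dimension $m$. So each restriction has a nonzero continuous part, and $T$ has continuous multiplicity at least $m$. Theorem~\ref{thm:iet} then forces the multiplicity and the genus to equal $m$, and the number of intervals to equal $2m+1$.

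Glue the top of $[0,\gamma]\times[0,1]$ to the bottom by $T$, and glue the vertical sides to each other. The resulting translation surface has one face, $2m+2$ edges and at least one vertex, so its genus is at most $m+1$. Its vertical flow is minimal and splits into $m$ isomorphic invariant pieces. Each piece has a nonzero continuous part, because the time one map is $T\times\Id$. By Theorem~\ref{thm:flow} the genus is $m+1$ and the continuous multiplicity is $m$.
\end{proof}

\section{Getting ergodic examples}

We start from $2m$ disjoint copies of the rotation $R$ and mix them in stages. At each stage the sheets are relabelled by a matrix valued function whose Fourier coefficients are, up to a small total error, multiples of unitary matrices. Such a relabelling mixes the sheets while keeping a certain $m\times m$ spectral measure close to a scalar one.

Let $m$ be even, and let $e_k$, $k\in\Z/m\Z$, be the standard basis of $\C^m$. Define signed permutation matrices $J_1,J_2$ by
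$$J_ie_k=e_{k+1},\quad J_ie_{k+1}=-e_k\qquad\text{for }k\equiv i\pmod 2.$$
They generate a finite group $\calG$ that acts transitively on the $2m$ points $Y=\{\pm e_k\}$. Since $J_i^*=J_i^{-1}=-J_i$,
\begin{equation}\label{eq:conformal}
(a\Id+bJ_i^{-1})^*(a\Id+bJ_i^{-1})=(a^2+b^2)\Id\qquad\text{for }a,b\in\R.
\end{equation}
For $0\le s,t<1/8$ define $A_{s,t}:\T\to\calG$ to be
$$J_1\text{ on }[0,s),\quad J_1^{-1}\text{ on }[\tfrac14,\tfrac14+s),\quad J_2\text{ on }[\tfrac12,\tfrac12+t),\quad J_2^{-1}\text{ on }[\tfrac34,\tfrac34+t),$$
and $\Id$ elsewhere. On $\T\times Y$, with the uniform probability measure, let
$$T_{s,t}(x,y)=(x+\rho,A_{s,t}(x)y).$$
Cutting each circle at the eight endpoints above and at $-\rho$ shows that $T_{s,t}$ is an exchange of at most $18m$ intervals.

Put $b_1=s$ and $b_2=\frac12+t$. Call $(s,t,G)$ \emph{admissible} if $s,t\in[0,\frac18)\cap(\Z\rho+\Z)$ and $G:\T\to\calG$ is a right continuous step function such that
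\begin{equation}\label{eq:A}
A_{s,t}(x)=G(x+\rho)^{-1}G(x)\quad\text{for all }x,\tag{A}
\end{equation}
\begin{equation}\label{eq:B}
G(b_i)\text{ and }G(b_i+\tfrac14)\text{ are powers of }J_i\text{ for }i=1,2.\tag{B}
\end{equation}
The triple $(0,0,\Id)$ is admissible. By (\ref{eq:A}) the map $(x,y)\mapsto(x,G(x)y)$ conjugates $T_{s,t}$ to $R\times\Id$. Let $F_i:\T\to\calG$ equal $J_i^{-1}$ on $[0,\frac14)$ and $\Id$ elsewhere.

\begin{lem}\label{lem:step}
Let $(s,t,G)$ be admissible and $i\in\{1,2\}$. For every large enough good $q$ there is an admissible $(s',t',G')$ in which $b_i$ is increased by $\epsilon=\epsilon(q)$, the other parameter is unchanged, and
$$G'(x)=F_i(q(x-b_i))\,G(x)$$
outside a set of measure at most $4q\epsilon<4/q$.
\end{lem}

\begin{proof}
Write $b=b_i$ and $J=J_i$. Set
$$N(x)=\#\{1\le k\le q:x-k\rho\in[b,b+\tfrac14)\}-\frac{q-1}4,\qquad G'=J^{-N}G.$$
Since $q\rho\equiv\epsilon\pmod 1$,
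$$N(x+\rho)-N(x)=\chi_{[b,b+\epsilon)}(x)-\chi_{[b+\frac14,b+\frac14+\epsilon)}(x).$$
For large $q$, on the closure of each of these two intervals $G$ is a constant power of $J$ and $A_{s,t}=\Id$. There $G(x+\rho)=G(x)$ by (\ref{eq:A}). So
$$G'(x+\rho)^{-1}G'(x)=G(x+\rho)^{-1}J^{N(x+\rho)-N(x)}G(x)$$
equals $J$ on the first interval, $J^{-1}$ on the second, and $A_{s,t}(x)$ elsewhere. This is (\ref{eq:A}) for the new triple.

An index $k$ is counted in $N(x)$ when
$$q(x-b)-kp-k\epsilon\in[0,q/4)\pmod q.$$
Suppose $q(x-b)$ is at distance more than $q\epsilon$ from $\{0,\frac14\}$ in $\T$. This excludes a set of $x$ of measure at most $4q\epsilon$. Because $q/4\equiv\frac14\pmod 1$, the term $k\epsilon$ can then be dropped. As $kp$ runs through all residues modulo $q$, we are counting the points of $q(x-b)+\Z$ in $[0,q/4)$. Hence $N(x)=\chi_{[0,1/4)}(q(x-b))$, which gives the formula for $G'$.

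Condition (\ref{eq:B}) holds at $b+\epsilon$ and $b+\frac14+\epsilon$, since $G$ is a power of $J$ there. If $x$ is one of the other two points in (\ref{eq:B}), then $x-b$ is $\frac12+K\rho$ or $\frac34+K\rho$ modulo $1$, for an integer $K$ independent of $q$. So $q(x-b)$ is $\frac12+K\epsilon$ or $\frac34+K\epsilon$ modulo $1$. For large $q$ this gives $N(x)=0$ and $G'(x)=G(x)$.
\end{proof}

We keep track of two quantities. The first controls multiplicity. For a square integrable matrix function $G$ on $\T$, with Fourier coefficients $\hat G(k)$, let
$$M_k=\hat G(k)^*\hat G(k),\qquad\delta(G)=\sum_{k\in\Z}\Big\|M_k-\frac{\tr M_k}m\Id\Big\|,$$
where $\|\cdot\|$ is the operator norm. The second controls ergodicity. Let $P$ be the permutation representation of $\calG$ on the space $\ell_0^2(Y)$ of functions of mean zero, and let
$$D_k(G)=\int_\T e^{2\pi ikx}P(G(x))\,dx,\qquad L_i=\tfrac34\Id+\tfrac14P(J_i)^{-1}.$$
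Each $L_i$ is a contraction, and $\|L_iw\|=\|w\|$ only if $P(J_i)w=w$. By transitivity no nonzero $w\in\ell^2_0(Y)$ is fixed by both $J_1$ and $J_2$. So
\begin{equation}\label{eq:contract}
\|L_2L_1\|<1.
\end{equation}

\begin{lem}\label{lem:limits}
In Lemma~\ref{lem:step}, as $q\to\infty$ we have $\delta(G')\to\delta(G)$, and $D_k(G')\to L_iD_k(G)$ for each $k$.
\end{lem}

\begin{proof}
Let $\|\cdot\|_2$ be the $L^2$ norm built from the Hilbert--Schmidt norm. By Cauchy--Schwarz and Parseval,
$$|\delta(H)-\delta(H')|\le2(\|H\|_2+\|H'\|_2)\,\|H-H'\|_2.$$
So for both claims we may replace $G'$ by $F_i(q(x-b_i))G(x)$. The second claim follows because $P(F_i(q(x-b_i)))$ converges weakly to its mean $L_i$.

Multiplication by $F_i(q(x-b_i))$ preserves $\|\cdot\|_2$. So it suffices to prove the first claim when $G$ is a trigonometric polynomial. We have $\hat F_i(0)=\frac34\Id+\frac14J_i^{-1}$, and every other $\hat F_i(l)$ is a scalar multiple of $J_i^{-1}-\Id$. By (\ref{eq:conformal}), $\hat F_i(l)^*\hat F_i(l)=a_l\Id$ with $a_l\geq 0$, and $\sum a_l=1$ by Parseval. Once $q$ exceeds twice the degree of $G$, the Fourier coefficient of the product at $lq+k$, $|k|<q/2$, is $\hat F_i(l)\hat G(k)$ times a scalar of modulus one. The corresponding matrix in the definition of $\delta$ is $a_lM_k$. Summing over $l$ and $k$ gives exactly $\delta(G)$.
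\end{proof}

We now choose admissible triples $(s_n,t_n,G_n)$ and integers $\tau_n$, starting from $(0,0,\Id)$ and $\tau_0=1$. At stage $n$ apply Lemma~\ref{lem:step} with $i=1$ if $n$ is odd and $i=2$ if $n$ is even. By Lemma~\ref{lem:limits} we can take $q$ so large that
\begin{enumerate}
\item $\delta(G_n)\le\delta(G_{n-1})+2^{-n-1}$,
\item $\|D_k(G_n)-L_iD_k(G_{n-1})\|\le1/n$ for $|k|\le n$,
\item $\epsilon(q)\le2^{-n-4}/\tau_{n-1}$.
\end{enumerate}
Write $T_n=T_{s_n,t_n}$, and let $\psi(x,y)=e^{2\pi ikx}w(y)$ with $w\in\ell_0^2(Y)$. The conjugacy to $R\times\Id$ turns $\psi$ into $e^{2\pi ikx}P(G_n(x))w$. So the projection of $\psi$ to the $T_n$-invariant functions has norm $\|D_k(G_n)w\|$. By the mean ergodic theorem we can choose $\tau_n\ge\tau_{n-1}$ with
\begin{equation}\label{eq:average}
\Big\|\frac1{\tau_n}\sum_{l=0}^{\tau_n-1}\psi\circ T_n^l\Big\|\le\Big(\|D_k(G_n)\|+\frac1n\Big)\|w\|
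\end{equation}
for all $|k|\le n$ and all $w$. This completes stage $n$.

By the third condition, $s_n$ and $t_n$ increase to limits $s,t\in(0,\frac1{16}]$. Let $T=T_{s,t}$. The functions $A_{s,t}$ and $A_{s_n,t_n}$ differ on a set of measure at most $2^{-n}/\tau_n$. Hence
\begin{equation}\label{eq:close}
T^l=T_n^l\text{ for all }0\le l\le\tau_n,\text{ outside a set of measure at most }2^{-n}.
\end{equation}
Likewise, for each fixed $l$, the measure of $\{T^l\neq T_n^l\}$ tends to $0$.

\begin{prop}\label{prop:final}
The IET $T$ is minimal and uniquely ergodic, and its spectral multiplicity is at least $m$.
\end{prop}

\begin{proof}
The second condition and (\ref{eq:contract}) show that $D_k(G_n)\to0$ for each $k$. By (\ref{eq:average}) and (\ref{eq:close}), the $T$-averages of $e^{2\pi ikx}w(y)$ over $\tau_n$ steps tend to $0$ in $L^2$. So every $T$-invariant function is orthogonal to all of these functions, and depends only on $x$. It is then constant, since $R$ is ergodic. Thus $T$ is ergodic, and therefore minimal. Any invariant probability measure projects to Lebesgue measure on $\T$. It is then absolutely continuous, and so it is the uniform measure.

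For $v\in\C^m$ let $f_v(x,y)=y\cdot v=\sum_k y_kv_k$. The matrices $G_n(x)$ are real orthogonal, so the conjugacy from $T_n$ to $R\times\Id$ turns $f_v$ into
$$y\cdot G_n(x)v=\sum_ke^{2\pi ikx}\,y\cdot\hat G_n(k)v.$$
The $k^{th}$ term is an eigenfunction of frequency $k\rho$, with squared norm $|\hat G_n(k)v|^2/m$. Therefore the spectral measure of $f_v$ for $T_n$ is $\frac1mv^*\mathbf M_nv$, where $\mathbf M_n$ is the matrix valued measure on $\T$ with mass $\hat G_n(k)^*\hat G_n(k)$ at $k\rho$. Its total mass is $\Id$. Its traceless part has total variation $\delta(G_n)$, which is at most $\frac12$ by the first condition.

The correlations of $f_v$ for $T_n$ converge to those for $T$. So $\mathbf M_n$ converges weakly to a matrix valued measure $\mathbf M$, and $\frac1mv^*\mathbf Mv$ is the spectral measure of $f_v$ for $T$. Write $d\mathbf M=M\,d\sigma$, where $\sigma=\frac1m\tr\mathbf M$ is a probability measure. Total variation is lower semicontinuous under weak convergence, so
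$$\int\|M-\Id\|\,d\sigma\le\tfrac12.$$
Hence $M$ is invertible on a set of $\sigma$ measure at least $\frac12$. The rank of $M$ is the multiplicity function of $T$ on the invariant subspace generated by the $f_v$. So the spectral multiplicity is at least $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Proposition~\ref{prop:final} gives the IET. Its suspension with roof $1$ is minimal and uniquely ergodic. Regard the $f_v$ as functions on the suspension that are constant in the flow coordinate. Their matrix spectral measure is the periodic extension of $\mathbf M$ to $\R$, multiplied by $(\sin\pi\xi/\pi\xi)^2$. This factor vanishes only at nonzero integers, which carry no mass because $T$ is ergodic and the $f_v$ have mean zero. So the flow also has multiplicity at least $m$.

The suspension is the vertical flow on a connected $2m$-sheeted cover of a torus. The cover is branched over eight points, each with monodromy $J_i^{\pm1}$. As $J_i^2=-\Id$, each monodromy consists of $m/2$ cycles of length four. The Riemann--Hurwitz formula gives $2g-2=8(2m-m/2)$, so $g=6m+1$.
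\end{proof}

\end{document}
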